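\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lsa}{\lessapprox}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title[Critical restriction estimates without conjugate points]{Critical restriction estimates for eigenfunctions on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
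Let $e_\la$ be a normalized Laplace eigenfunction on a closed manifold without conjugate points. Uniformly over unit geodesic segments $\gamma$, we prove $\|e_\la\|_{L^4(\gamma)}\lesssim\la^{1/4}(\log\la)^{-1/2}$ in dimension two and $\|e_\la\|_{L^2(\gamma)}\lesssim\la^{1/2}(\log\la)^{-1/2}$ in dimension three. The first bound doubles the logarithmic exponent known for nonpositive curvature. The second removes the constant curvature hypothesis from theorems of Chen--Sogge, Blair and Zhang. In every dimension, we also prove the sharp $L^2$ restriction bound for spectral windows of width $1/\log\la$ on all submanifolds of codimension at least three.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$. Put $P=\sqrt{-\Delta}$ and $L=\log\la$, where $\la\geq3$. For a compact submanifold $\Sigma$ of codimension $m$, write
\[
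\cE_p(\Sigma;\la,\delta)=\|\one_{[\la,\la+\delta]}(P)\|_{L^2(M)\to L^p(\Sigma)} .
\]
This bounds $\|e_\la\|_{L^p(\Sigma)}$ whenever $Pe_\la=\la e_\la$ and $\|e_\la\|_{L^2(M)}=1$. The letter $\gamma$ denotes a geodesic segment of unit length.

\subsection*{Known results}
On every manifold,
\begin{gather}
\sup_\gamma\cE_p(\gamma;\la,1)\lesssim\la^{\frac{n-1}4}\quad\text{for }(n,p)=(2,4),\ (3,2),\label{loc1}\\
\cE_2(\Sigma;\la,1)^2\lesssim\la^{m-1}\quad(m\ge3),\qquad \cE_2(\Sigma;\la,1)^2\lesssim\la L\quad(m=2).\label{loc2}
\end{gather}
The case $(3,2)$ of \eqref{loc1} is due to Chen and Sogge \cite{CS}. The rest is due to Burq, G\'erard and Tzvetkov \cite{BGT} and Hu \cite{Hu}. The constants in \eqref{loc2} are uniform over geodesic segments. For $m=2$, Wang and Zhang \cite{WZ26} recently improved $\la L$ to $o(\la L)$ and showed that this is optimal for smooth $\Sigma$.

The two pairs in \eqref{loc1} are the critical ones. The best results for them under curvature hypotheses are as follows.

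\emph{Dimension two.} For nonpositive curvature, Chen and Sogge proved $\|e_\la\|_{L^4(\gamma)}=o(\la^{1/4})$. Following Xi and Zhang \cite{XZ}, Blair \cite{Bl18} obtained $\la^{1/4}L^{-1/4}$. This is also the rate known for the smaller $L^2(\gamma)$ norm \cite{BS}. These arguments give $L^{-1/2}$ when the curvature is strictly negative.

\emph{Dimension three.} For \emph{constant} nonpositive curvature, Chen and Sogge proved $\|e_\la\|_{L^2(\gamma)}=o(\la^{1/2})$. For constant negative curvature, Blair \cite{Bl18} obtained $\la^{1/2}L^{-1/2+\e}$ and Zhang \cite{Zh17} obtained $\la^{1/2}L^{-1/2}$. All three papers leave variable curvature open. To my knowledge not even $o(\la^{1/2})$ was known for variable negative curvature.

\emph{Codimension $m\ge2$.} For nonpositive curvature, Chen \cite{Ch} proved a gain of $L^{-1/2}$ when $p>2$. At $p=2$, pointwise kernel bounds give this gain only when $2\dim\Sigma<n-1$.

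\subsection*{New results}
\emph{Throughout, $M$ has no conjugate points.} This covers nonpositive curvature, and also Anosov geodesic flows \cite{Kl}.

\begin{theorem}\label{T1}
Let $(n,p)=(2,4)$ or $(3,2)$. Then
\begin{equation}\label{main}
\sup_\gamma\cE_p(\gamma;\la,L^{-4})\le C\la^{\frac{n-1}4}L^{-1/2}.
\end{equation}
If the geodesic flow is Anosov, in particular if the curvature is negative, the width $L^{-4}$ can be replaced by $L^{-1}$.
\end{theorem}

\begin{theorem}\label{T2}
For every compact smooth embedded submanifold $\Sigma$ of codimension $m\ge3$,
\[
\cE_2(\Sigma;\la,L^{-1})\le C\la^{\frac{m-1}2}L^{-1/2}.
\]
For $n\geq 4$ the constant is uniform over unit geodesic segments.
\end{theorem}

Combine these with H\"older's inequality and the bound $\|e_\la\|_\infty\lesssim\la^{(n-1)/2}L^{-1/2}$ of \cite{Be,Bo}. This gives the same gain for all dimensions and exponents.

\begin{corollary}
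Put $\sigma(2,p)=\max(\frac14,\frac12-\frac1p)$, and $\sigma(n,p)=\frac{n-1}2-\frac1p$ for $n\ge3$. For all $n\ge2$ and $2\le p\le\infty$,
\[
\sup_\gamma\|e_\la\|_{L^p(\gamma)}\le C\la^{\sigma(n,p)}(\log\la)^{-1/2}.
\]
\end{corollary}

In dimension three the curve need not be a geodesic.

\begin{theorem}\label{T3}
Let $n=3$, let $\Sigma$ be a smooth closed embedded curve, and put $N=\la^{1/2}+\sup_{\la/8\le\mu\le8\la}\cE_2(\Sigma;\mu,1)$. Then
\[
\cE_2(\Sigma;\la,L^{-1})^2\lesssim N^2L^{-1}+\la L^{-1/2}.
\]
The last term can be dropped if the flow is Anosov or if $\Sigma$ has nowhere vanishing geodesic curvature.
\end{theorem}

The estimates of Wang and Zhang are proved for the smoothed unit-width projector. They give $N^2=o(\la L)$ in general \cite{WZ26}, and $N^2\lesssim\la$ for nonvanishing geodesic curvature \cite{WZ21}. Thus $\|e_\la\|_{L^2(\Sigma)}=o(\la^{1/2})$ for \emph{every} curve in Theorem \ref{T3}, and the bound is $O(\la^{1/2}L^{-1/2})$ for nonvanishing geodesic curvature.

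Theorem \ref{T2} and the Anosov case of Theorem \ref{T1} are sharp, as estimates for spectral windows, on every manifold to which they apply. On the flat $2$-torus, \eqref{main} is false for width $L^{-1}$, so some narrowing of the window is necessary when $n=2$. Both facts are shown in Section \ref{S:sharp}. I do not know whether narrowing is necessary when $n=3$.

\subsection*{Method}
The proofs in \cite{CS,XZ,Bl18,Zh17} estimate one oscillatory integral for each deck transformation. They need nondegeneracy of the distance function between two geodesics, and this is where constant curvature enters when $n=3$. We use two different arguments.

For directions transverse to $\Sigma$, we attach to each crossing of $\Sigma$ an approximate projection and a Jacobi field vanishing at the crossing. Without conjugate points, $n$ such fields cannot be pairwise symplectically orthogonal. By an uncertainty principle, any product of $n$ distinct projections is then small. This forces the sum of all the projections to be bounded.

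For directions tangent to $\gamma$, we choose the propagation time according to $\gamma$. If the linearized flow along $\gamma$ grows slowly, we can propagate far beyond time $L$. If it grows quickly, the contributions of the returns to $\gamma$ decay.

Several ingredients have precedents. Canzani and Galkowski \cite{CG} use an uncertainty principle for two coisotropic localizations. Lemma \ref{L:sum} adapts an argument of Pisier \cite{Pi}. Orbit-dependent Ehrenfest times appear in \cite{DJN}, and Blair \cite{Bl26} uses long propagation times for slowly growing flows. Zhang \cite{Zh26} uses integrated Jacobi field bounds to prove sharp $L^q(M)$ estimates without conjugate points.

\section{Set-up}

Rescale the metric so that the injectivity radius exceeds $100$ and geodesic segments of length $10$ have Fermi charts of radius $10$ with uniform bounds. This changes window widths by a constant factor, which is harmless. We may assume that $\la$ is large. Put
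\[
h=\la^{-1},\qquad D=\frac{-\Delta-\la^2}{2\la},\qquad U(t)=e^{-itD}.
\]
The symbol of $hD$ is $(|\xi|^2-1)/2$. Its Hamilton field $X$ generates the geodesic flow $\vp_t$ on $T^*M\simeq TM$. We give $S^*M$ the Sasaki metric, and $d\vp_t$ always means the differential of the flow on $S^*M$. Since $d\vp_t$ preserves $X$ and is symplectic on $X^\perp$, we have $\|(d\vp_t)^{-1}\|=\|d\vp_t\|\ge1$. Fix $C_0\ge1$ with $\|d\vp_t\|\le e^{C_0|t|}$. For a small $\e>0$ put
\[
\theta=h^\e,\qquad\kappa=\e/20,\qquad T_0=\kappa L/(8C_0).
\]

We write $A\lsa B$, or $A=O_*(B)$, if $|A|\le Ch^{-K\e}B$ with $K$ independent of $\e$ and $h$. Constants $C$, including those in $\lesssim$, may depend on $\e$. Only finitely many such bounds are used. We fix $\e$ so small that every term $O_*(h^c)$ with $c>0$ that occurs is $O(h^{c/2})$. All constants are uniform over unit geodesic segments.

\subsection*{Calculus}
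A symbol is \emph{tame} if it is supported in $\{\frac12\le|\xi|\le2\}$ and each of its $C^l$ norms is $\lsa1$. A \emph{tame neighbourhood} is one of radius $ch^{K\e}$. An operator is \emph{negligible} if, for each $l$, its norm between any fixed semiclassical Sobolev spaces is $\lsa h^l$.

Let $\Op^0$ be the left semiclassical quantization built from a fixed atlas. Thus $\Op^0(a)u(x)=0$ if $a(x,\cdot)\equiv0$. Put $\Op(a)=\frac12(\Op^0(a)+\Op^0(\bar a)^*)$, which is self-adjoint for real $a$. Remainders in the calculus \cite[Chs.~4, 14]{Zw} are controlled by finitely many derivatives. So for tame $a,b$ we have $\|\Op(a)\|\lesssim\sup|a|+O_*(h^{1/2})$ and, modulo $O_*(h)$ in $L^2\to H^l_h$,
\begin{equation}\label{calc}
\begin{gathered}
\Op(a)\equiv\Op^0(a),\qquad\Op(a)\Op(b)\equiv\Op(ab),\\
\tfrac ih[\Op(a),\Op(b)]\equiv\Op(\{a,b\}),\qquad i[D,\Op(a)]\equiv\Op(Xa).
\end{gathered}
\end{equation}
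The same rules hold for $\Op^0$. For $|t|\le2T_0$ the symbol $a\circ\vp_t$ is tame. Duhamel's formula then gives Egorov's theorem,
\begin{equation}\label{egorov}
U(-t)\Op(a)U(t)=\Op(a\circ\vp_t)+O_*(h).
\end{equation}
Products of operators whose symbols have disjoint supports are negligible. Let
\[
\Pi_0=\one_{[\la/4,4\la]}(P),\qquad\Pi_1=\one_{|D|\le h^{-1/2}}.
\]
Then $(1-\Pi_0)\Op(a)$ is negligible. By the elliptic parametrix for powers of $hD$, so is $(1-\Op(e))\Pi_1$ if $e$ is tame and equals $1$ on a tame neighbourhood of $S^*M$.

\subsection*{Transverse and tangential parts}
By a partition of unity we work in one Fermi chart $(y,z)\in\R^{n-m}\times\R^m$, with $\Sigma=\{z=0\}$ and dual variables $(\eta,\zeta)$. If $\Sigma$ has a boundary, we first extend it slightly. On $\Sigma$ we have $|\xi|^2=|\eta|_y^2+|\zeta|^2$ and $Xz_\nu=\zeta_\nu$. Let $Ru(y)=\chi(y)u(y,0)$, where $\chi$ is a cutoff. For curves, $y$ is arclength and $\supp\chi\subset(-1,1)$.

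Let $p=4$ if $n=2$, and $p=2$ otherwise. Put
\[
N=\la^{\frac{m-1}2}+\sup_{\la/8\le\mu\le8\la}\|R\one_{[\mu,\mu+1]}(P)\|_{L^2\to L^p}.
\]
This is bounded by \eqref{loc1}, by \eqref{loc2}, or by a constant times the $N$ of Theorem \ref{T3}.

Extend the metric $|\eta|_y$ to $\R^{n-m}$. Take a smooth increasing $\beta$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[4,\infty)$. Set
\[
B=b(y,hD_y),\qquad b(y,\eta)=\beta\big((1-|\eta|_y^2)/\theta^2\big).
\]
The operator $B$ is uniformly bounded on $L^2$. For curves it is a Fourier multiplier of total variation $2$, so it is uniformly bounded on $L^4$ and $L^{4/3}$ too.

Let $Z_{\rm tr}$ and $Z_{\tan}$ be the sets of unit covectors over $\supp\chi\times\{0\}$ with $|\zeta|\ge\theta$ and $|\zeta|\le2\theta$, respectively. Let $(E,Z)$ be $(B,Z_{\rm tr})$ or $(1-B,Z_{\tan})$. For tame $a$,
\begin{equation}\label{micro}
a=1\text{ on a tame neighbourhood of }Z\quad\Longrightarrow\quad ER(1-\Op(a))\Pi_1\text{ is negligible}.
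\end{equation}
To see this, insert a cutoff to $|z|\le h^{K\e}$ before restricting, and insert $\Op(e)$ next to $\Pi_1$, with $e$ supported in $||\xi|-1|\le h^{K\e}$. For large $K$ the symbols in the resulting product have no common support.

Finally, when $p=2$ we have the local smoothing estimate
\begin{equation}\label{smooth}
\int_0^1\|R\Pi_0U(t)v\|_2^2\,dt\lesssim N^2\|v\|^2 .
\end{equation}
Indeed, take $\rho\in C_c^\infty(\R)$ with $|\hat\rho|\ge1$ on $[-1,1]$. By Plancherel's theorem in $t$, the left side is
\[
\lesssim\int\|R\Pi_0\rho(s-D)v\|_2^2\,ds\lesssim N^2\int\|\rho(s-D)v\|^2ds\lesssim N^2\|v\|^2.
\]

\section{Jacobi fields}

Along the geodesic with initial vector $w\in S^*M$, identify normal fields with $\R^{n-1}$-valued functions using a parallel orthonormal frame. Let $Y_w(t)$ be the matrix Jacobi field with $Y_w(0)=0$ and $Y_w'(0)=I$. It is invertible for $t\neq0$. The Wronskian $\cW(J,\tilde J)=\langle J,\tilde J'\rangle-\langle J',\tilde J\rangle$ of two Jacobi fields is constant. Up to sign it is the symplectic form.

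The first lemma is classical in substance \cite{Gr,Eb,Bo}.

\begin{lemma}\label{L:green}
Uniformly in $w$ and $t\ge\frac12$, we have $\|Y_w(t)^{-1}\|\lesssim1$ and $\|d\vp_t(w)\|\lesssim\|Y_w(t)\|$. If the times $t_i\ge1$ are $1$-separated, then $\sum_i\|Y_w(t_i)^{-1}\|^2\lesssim1$.
\end{lemma}

\begin{proof}
For $c\in\R$ let $Y^c$ be the matrix Jacobi field with $Y^c(c)=0$ and $(Y^c)'(c)=I$. Thus $Y:=Y_w=Y^0$. The matrix $V_c=(Y^c)'(Y^c)^{-1}$ is symmetric and solves the Riccati equation on both half-lines $t\ne c$. By the Riccati comparison lemma of Green and Eberlein \cite{Gr,Eb}, $\|V_c(t)\|\le k\coth(k|t-c|)$ if the curvature is at least $-k^2$.

For $c,t>b$, reduction of order gives
\begin{equation}\label{red}
Y^c(t)=Y^b(t)\,\Xi_b(c,t)\,Y^b(c)^T,\qquad\Xi_b(c,t)=\int_c^t(Y^b)^{-1}(Y^b)^{-T}ds.
\end{equation}
Hence $V_c(t)-V_b(t)=Y^b(t)^{-T}\Xi_b(c,t)^{-1}Y^b(t)^{-1}$.

Take $t=1$ and $b=-1$. We get $V_0(1)-V_{-1}(1)\ge c_0I$ with a uniform $c_0>0$, and $V_c(1)<V_{-1}(1)$ for $c>1$. So $V_0(1)-V_c(1)\ge c_0I$. Now take $b=0$. This gives $\Xi_0(1,c)\le CI$ for all $c>1$. Taking traces, $\int_1^\infty\|Y^{-1}\|^2dt\lesssim1$. Since $(Y^{-1})'=-Y^{-1}V_0$, the norm $\|Y^{-1}\|$ changes by a bounded factor on unit intervals in $[\frac12,\infty)$. The first and last claims follow.

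Fix $t\geq\frac12$. Write a normal Jacobi field as $J=Yv+\tilde J$ with $\tilde J(t)=0$. Then $\tilde J'(0)=V_t(0)J(0)$, so $|v|\lesssim|J(0)|+|J'(0)|$. Constancy of the Wronskian gives $\tilde J'(t)=-Y(t)^{-T}J(0)$. Since $Y'=V_0Y$, we obtain $|J(t)|+|J'(t)|\lesssim\|Y(t)\|(|J(0)|+|J'(0)|)$.
\end{proof}

\begin{lemma}\label{L:wronsk}
Let $T\geq1$, and let $-1\le t_1<\dots<t_n\le T$ have gaps at least $\tau$. Let $J_1,\dots,J_n$ be normal Jacobi fields along one geodesic, with $J_i(t_i)=0$ and $|J_i'(t_i)|\ge1$. Then
\[
\max_{i<k}|\cW(J_i,J_k)|\gtrsim\tau e^{-2C_0T}.
\]
\end{lemma}

\begin{proof}
Use \eqref{red} with $b=-2$, and write $\Xi=\Xi_{-2}$. Then $J_i(t)=Y^{b}(t)\Xi(t_i,t)v_i$, where $v_i=Y^{b}(t_i)^TJ_i'(t_i)$. By Lemma \ref{L:green}, $|v_i|\gtrsim1$. Evaluating the Wronskian at $t_k$ gives
\[
\cW(J_i,J_k)=\langle\Xi(t_i,t_k)v_i,v_k\rangle .
\]
The $n$ vectors $v_i\in\R^{n-1}$ satisfy a relation $\sum c_iv_i=0$ with $\max|c_i|=1$. Put $u_l=\sum_{i\le l}c_iv_i=-\sum_{k>l}c_kv_k$. Then $|u_l|\gtrsim1$ for some $1\le l<n$. By additivity of $\Xi$,
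\[
\sum_{i<k}c_ic_k\cW(J_i,J_k)=-\sum_{l=1}^{n-1}\langle\Xi(t_l,t_{l+1})u_l,u_l\rangle .
\]
Finally, $\Xi(t_l,t_{l+1})\ge\tau e^{-2C_0(T+2)}I$.
\end{proof}

\begin{lemma}\label{L:stab}
Let $T\ge1$ and $G=\max_{|t|\le T}\|d\vp_t(w_0)\|$. There is a uniform $c>0$ such that the following hold for $w\in S^*M$ with $d(w,w_0)\le c/(TG^4)$ and $|t|\le T$.
\begin{enumerate}
\item The derivatives of $\vp_t$ of order $l$ at $w$ are at most $C_l(TG)^{K_l}$.
\item $\|d\vp_t(w)\|$ is within a factor $2$ of $\|d\vp_t(w_0)\|$.
\item For $t\ge1$, the singular values of $Y_w(t)$ are within a factor $2$ of those of $Y_{w_0}(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a ball about $w_0$ on which $\|d\vp_t\|\le2G$ for $|t|\le T$. There the propagator $d\vp_t(d\vp_s)^{-1}$ of the variational equation has norm at most $4G^2$. The $l$th covariant derivative of $\vp_t$ solves the variational equation with a source that is a polynomial in lower derivatives, with bounded coefficients. For $l=2$ the source is $O(G^2)$. Duhamel's formula and induction give (1) on this ball, with the bound $CTG^4$ for $l=2$.

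By continuity the ball can therefore be taken of radius $c/(TG^4)$. On it, the norm of $d\vp_t$ and the singular values of its block $Y_w(t)$ vary by $O(c)$. These quantities are bounded below, by Lemma \ref{L:green} in the case of $Y_w(t)$. This proves (2) and (3).
\end{proof}

\section{Two operator lemmas}

\begin{lemma}\label{L:sum}
Let $0\le Q_j\le1$ be finitely many operators on a Hilbert space. Suppose that
\[
\Big\|\sum_{j_1,\dots,j_n\ \mathrm{distinct}}Q_{j_1}\cdots Q_{j_n}\Big\|\le1 .
\]
Then $S=\sum_jQ_j$ satisfies $\|S\|\le n!$.
\end{lemma}

\begin{proof}
The indicator that $j_1,\dots,j_n$ are distinct is $\det(\delta_{j_aj_b})_{a,b}$. So the sum above equals $\sum_\pi\operatorname{sgn}(\pi)S_\pi$. Here $\pi$ runs over permutations of $\{1,\dots,n\}$, and $S_\pi$ is the sum of $Q_{j_1}\cdots Q_{j_n}$ over all tuples that are constant on each cycle of $\pi$. In particular $S_{\rm id}=S^n$.

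We claim that $\|S_\pi\|\le\|S\|^{c(\pi)}$, where $c(\pi)$ is the number of cycles. For each cycle of length at least $2$, introduce an auxiliary tensor factor $\ell^2(\{j\}\cup\{*\})$ with matrix units $e_{ij}$. For a position $a$ in that cycle, let $X_a$ be
\[
\sum_jQ_j\otimes e_{*j},\qquad\sum_jQ_j\otimes e_{jj},\qquad\text{or}\qquad\sum_jQ_j\otimes e_{j*},
\]
according as $a$ is the smallest, an intermediate, or the largest element of the cycle. It acts as the identity on the other auxiliary factors. For a fixed point $a$ let $X_a=S\otimes I$. Then $X_1\cdots X_n=S_\pi\otimes e_{**}\otimes\dots\otimes e_{**}$. The first and third displayed operators have norm $\|\sum Q_j^2\|^{1/2}\le\|S\|^{1/2}$. The second has norm at most $1$. This proves the claim.

If $\|S\|\ge1$, it follows that $\|S\|^n\le1+(n!-1)\|S\|^{n-1}\le n!\,\|S\|^{n-1}$.
\end{proof}

Put $r=h^{2/3}$ and $\delta=h^{1/3}$, so that $\delta=h/r$ and $\delta^2=r$. Fix a real Schwartz function $\psi$ with $\psi(0)=1$ and compactly supported Fourier transform. Write $\Psi(x)=\psi(x)^2=\int\rho(s)e^{isx}ds$, with $\rho\in C_c^\infty$.

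Let $F=\Op(f)$ with $f$ real and tame, and let $a$ be tame. Taylor's formula in $s$ and \eqref{calc} give, for bounded $s$,
\begin{equation}\label{conj}
e^{isF/r}\Op(a)e^{-isF/r}=\Op(a+s\delta\{f,a\})+O_*(|s|\delta^2).
\end{equation}
In particular, $\Op(a)$ commutes with $\Psi(F/r)$ up to $O_*(\delta)$.

\begin{lemma}\label{L:unc}
Let $2\le l\le n$, let $f_1,\dots,f_l$ be real and tame, and put $F_i=\Op(f_i)$. Then
\[
\|\Op(\{f_1,f_l\})\,\Psi(F_1/r)\cdots\Psi(F_l/r)\|\lsa h^{1/6}.
\]
\end{lemma}

\begin{proof}
Expand the middle factors as Fourier integrals. It suffices to bound $\Op(\{f_1,f_l\})\Psi(F_1/r)u$, where
\[
u=W\Psi(F_l/r)v,\qquad\|v\|=1,\qquad W=e^{is_2F_2/r}\cdots e^{is_{l-1}F_{l-1}/r},
\]
and the $s_i$ are bounded. By \eqref{conj}, $WF_lW^*=\tilde F+O_*(r)$, where $\tilde F=\Op(\tilde f)$ and $(\tilde f-f_l)/\delta$ is real and tame. Since $x\Psi(x)$ is bounded, $\|\tilde Fu\|\lsa r$. Put
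\[
A=\Op(\{f_1,\tilde f\})=\Op(\{f_1,f_l\})+O_*(\delta).
\]
As $[\tilde F,A]=O_*(h)$, we also have $\|\tilde FAu\|\lsa r$.

The function $\Theta(x)=\int_0^x\Psi=\int\rho(s)\frac{e^{isx}-1}{is}\,ds$ is bounded. By \eqref{conj},
\[
[e^{isF_1/r},\tilde F]=s\delta Ae^{isF_1/r}+O_*(|s|\delta^2).
\]
Therefore
\[
i[\Theta(F_1/r),\tilde F]=\delta A\Psi(F_1/r)+O_*(\delta^2).
\]
Apply this identity to $u$ and pair with $Au$. The left side gives $O_*(r)=O_*(\delta^2)$, by the bounds on $\tilde Fu$ and $\tilde FAu$. The right side gives $\delta\|\psi(F_1/r)Au\|^2+O_*(\delta^2)$. Hence $\|\psi(F_1/r)Au\|\lsa\delta^{1/2}$. It follows that $\|A\Psi(F_1/r)u\|\lsa\delta^{1/2}=h^{1/6}$.
\end{proof}

\section{The transverse part in codimension at least two}

\begin{proposition}\label{P:tr}
If $m\ge2$, then $\|BR\one_{|D|\le1/T_0}\|_{L^2\to L^2}^2\lesssim N^2/L$.
\end{proposition}

\begin{proof}
The function $T_0^{-1}\int_0^{T_0}e^{-itx}dt$ has modulus at least $\frac12$ for $|x|\le1/T_0$. So each $u$ in the range of $\one_{|D|\le1/T_0}$ equals $T_0^{-1}\int_0^{T_0}U(t)v\,dt$, with $v$ in the same range and $\|v\|\le2\|u\|$. By Cauchy--Schwarz it suffices to prove
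\begin{equation}\label{long}
\int_0^{T_0}\|BRU(t)v\|_2^2\,dt\lesssim N^2\|v\|^2\qquad\text{for }v=\Pi_1v.
\end{equation}

\emph{Step 1: flow boxes.} Put $\tau=\theta^2$. The sets $Z^\nu=Z_{\rm tr}\cap\{|\zeta_\nu|\ge\theta/m\}$, $1\le\nu\le m$, cover $Z_{\rm tr}$. Over a fixed small neighbourhood of $\supp\chi\times\{0\}$, consider the hypersurface
\[
\cS_\nu=\{z_\nu=0,\ |Xz_\nu|>\theta/(4m),\ \tfrac12<|\xi|<2\}.
\]
Since $|X^2z_\nu|\lesssim1$ and $\tau\ll\theta$, the function $t\mapsto z_\nu(\vp_tw)$ is strictly monotone on $|t|\le10\tau$ for each $w\in\cS_\nu$. So $(t,w)\mapsto\vp_{-t}w$ is a diffeomorphism from $(-4\tau,4\tau)\times\cS_\nu$ onto an open set. All derivatives of its inverse are $\lsa1$.

Choose $\nu'\ne\nu$, which is possible because $m\ge2$. Define a real tame symbol by
\[
f^\nu(\vp_{-t}w)=\alpha(t/\tau)\,\alpha_\nu(w)\,z_{\nu'}(w).
\]
Here $\alpha\in C_c^\infty(-4,4)$ equals $1$ on $[-3,3]$. The cutoff $\alpha_\nu\in C_c^\infty(\cS_\nu)$ has derivatives $\lsa1$ and equals $1$ on an open tame neighbourhood $\cS_\nu'$ of $Z^\nu$ in $\cS_\nu$.

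Choose tame symbols $0\le a^\nu\le1$, supported in the images of $(-2\tau,2\tau)\times\cS'_\nu$, such that $\sum_\nu a^\nu=1$ on a tame neighbourhood of $\bigcup_{0\le t\le\tau}\vp_{-t}Z_{\rm tr}$. We need two properties of $f^\nu$.

(i) \emph{For $0\le t\le\tau$, the symbol $f^\nu\circ\vp_{-t}$ vanishes at every covector $w'$ over $\supp\chi\times\{0\}$.} Indeed, suppose $\vp_{-t}w'=\vp_{-s}w$ with $w\in\cS_\nu$ and $|s|<4\tau$. Monotonicity forces $s=t$ and $w=w'$. So $z_{\nu'}(w)=0$.

(ii) \emph{For $w\in\cS'_\nu$, the Hamilton field $H_{f^\nu}$ along $\{\vp_tw:|t|<3\tau\}$ is invariant under the flow. It corresponds to a normal Jacobi field with $J(0)=0$ and $|J'(0)|\gtrsim1$.} Indeed, $Xf^\nu=0$ near this orbit segment. So $H_{f^\nu}$ commutes with $X$ and is tangent to the level sets of $|\xi|$. Also $f^\nu=z_{\nu'}$ on $\cS_\nu'$, so $df^\nu=dz_{\nu'}+c\,dz_\nu$ at $w$ for some $c\in\R$. Thus $H_{f^\nu}(w)=-\partial_{\zeta_{\nu'}}-c\,\partial_{\zeta_\nu}$, which is vertical and has length $\gtrsim1$.

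\emph{Step 2: one short time interval.} Define $\cC:L^2(M)\to L^2([0,\tau]\times\R^{n-m})$ by $\cC v=R\Pi_0U(t)v$. By \eqref{smooth}, $\|\cC\|\lesssim N$. We claim that
\begin{equation}\label{kill}
\|\cC\Op(f^\nu)\|\lsa hN.
\end{equation}
Let $F(t)=\Op^0(f^\nu\circ\vp_{-t})$. By (i), $RF(t)=0$ for $0\le t\le\tau$, so $R\Pi_0F(t)$ is negligible. By \eqref{calc}, $E(t):=F'(t)+i[D,F(t)]=O_*(h)$. Moreover,
\[
U(t)F(0)=F(t)U(t)-U(t)\int_0^tU(-s)E(s)U(s)\,ds .
\]
Apply $R\Pi_0$, and use Minkowski's inequality in $s$ together with \eqref{smooth}. This gives $\|\cC F(0)\|\lsa hN$. Since $\Op(f^\nu)-F(0)=O_*(h)$, \eqref{kill} follows.

The function $(1-\psi(x))/x$ is bounded. So \eqref{kill} implies
\[
\|\cC(1-\psi(\Op(f^\nu)/r))\|\lsa\delta N.
\]
Next, $\|R\|_{H^m_h\to L^2}\lesssim h^{-m/2}\le h^{-1/2}N$. Hence \eqref{micro} and \eqref{egorov} give, for $0\le t\le\tau$,
\[
BRU(t)\Pi_1=\sum_\nu BR\Pi_0U(t)\Op(a^\nu)\Pi_1+O_*(h^{1/2}N).
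\]
Combining the last two displays, for $v=\Pi_1v$ we get
\[
\int_0^\tau\|BRU(t)v\|_2^2\,dt\lesssim N^2\sum_\nu\|\psi(\Op(f^\nu)/r)\Op(a^\nu)v\|^2+O_*(\delta^2)N^2\|v\|^2 .
\]

Apply this to $U(j\tau)v$ for each integer $0\le j\le T_0/\tau$. There are $\lsa1$ such $j$. Fix $\nu$ and put
\[
f_j=f^\nu\circ\vp_{j\tau},\quad a_j=a^\nu\circ\vp_{j\tau},\quad\Psi_j=\Psi(\Op(f_j)/r),\quad Q_j=\Op(a_j)\Psi_j\Op(a_j).
\]
Then $0\le Q_j\le C$. By Fourier inversion, $\|\psi(A)-\psi(A')\|\lesssim\|A-A'\|$ for self-adjoint $A,A'$. So \eqref{egorov} shows that
\[
\|\psi(\Op(f^\nu)/r)\Op(a^\nu)U(j\tau)v\|^2=\langle Q_jv,v\rangle+O_*(\delta)\|v\|^2 .
\]
Thus \eqref{long} follows if $\|\sum_jQ_j\|\lesssim1$. We may restrict $j$ to one residue class modulo $5$.

\emph{Step 3: products of $n$ distinct factors.} Let $j_1,\dots,j_n$ be distinct indices in this class. Put $a=\prod_ia_{j_i}^2$, and let $w\in\supp a$. The orbit of $w$ meets $\cS'_\nu$ at times $t_i$ with $|t_i-j_i\tau|<2\tau$. These times are $\tau$-separated.

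By (ii), $H_{f_{j_i}}(w)$ corresponds to a normal Jacobi field $J_i$ along this orbit with $J_i(t_i)=0$ and $|J_i'(t_i)|\gtrsim1$. Also $\{f_{j_i},f_{j_k}\}(w)=\pm\cW(J_i,J_k)$. Reparametrize by arclength and apply Lemma \ref{L:wronsk} with $T=3T_0$. We find that
\[
\Omega:=\sum_{i<k}\{f_{j_i},f_{j_k}\}^2\quad\text{satisfies}\quad\Omega^{-1}\lsa1\ \text{ on }\supp a .
\]
So $a=\sum_{i<k}b_{ik}\{f_{j_i},f_{j_k}\}$, where the symbols $b_{ik}=a\{f_{j_i},f_{j_k}\}/\Omega$ are tame. Operators with tame symbols commute with each $\Psi_j$ up to $O_*(\delta)$. Hence
\[
Q_{j_1}\cdots Q_{j_n}=\sum_{i<k}\Op(b_{ik})\Psi_{j_1}\cdots\Psi_{j_{i-1}}\Big(\Op(\{f_{j_i},f_{j_k}\})\Psi_{j_i}\cdots\Psi_{j_k}\Big)\Psi_{j_{k+1}}\cdots\Psi_{j_n}+O_*(\delta).
\]
By Lemma \ref{L:unc} this is $O_*(h^{1/6})$. There are $\lsa1$ tuples, so the sum over all of them tends to $0$ in norm. Lemma \ref{L:sum}, applied to the $Q_j/C$, gives $\|\sum_jQ_j\|\lesssim1$.
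\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u=\one_{[\la,\la+1/L]}(P)u$ have norm $1$. Proposition \ref{P:tr} and \eqref{loc2} give $\|BRu\|_2^2\lesssim\la^{m-1}/L$.

Let $\Gamma=\beta_1(hD_{z_1}/\theta)\chi_1$. Here $\beta_1\in C_c^\infty(\R)$ equals $1$ on $[-4,4]$, and $\chi_1$ is a cutoff in the chart equal to $1$ near $\supp\chi\times\{0\}$. The symbol of $\Gamma$ is $1$ on a tame neighbourhood of $Z_{\tan}$. So, as in \eqref{micro}, $(1-B)R(1-\Gamma)\Pi_1$ is negligible.

The convolution kernel of $\beta_1(hD_{z_1}/\theta)$ has squared $L^2$ norm $C\la\theta$. The submanifold $\Sigma'=\{z_2=\dots=z_m=0\}$ has codimension $m-1\ge2$. Cauchy--Schwarz and \eqref{loc2} give
\[
\|R\Gamma u\|_2^2\lesssim\la\theta\|\chi_1u\|^2_{L^2(\Sigma')}\lesssim\theta\la^{m-1}L\lesssim\la^{m-1}/L.\qedhere
\]
\end{proof}

\section{The kernel up to a local Ehrenfest time}

In the next lemma $T$ may be much larger than $L$. The flow is controlled only on $\supp a$.

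\begin{lemma}\label{L:kernel}
Let $10\le T\le2L^4$, and let $\omega\in C_c^\infty(4,T)$ have each $C^l$ norm $O(1)$. Let $0\le a\le1$ be tame. Assume that $\|d\vp_t(w/|w|)\|\lsa1$ for $w\in\supp a$ and $|t|\le2T$. For $x,y\in M$ put
\[
\cA(x,y)=\{(w,t):\ 4\le t\le T,\ \ w\in S^*_yM\cap\supp a,\ \ \vp_tw\in S_x^*M\cap\supp a\}.
\]
Then $\#\cA(x,y)\lsa1$, and
\[
\Big|\int\omega(t)\big(\Op(a)U(t)\Op(a)\big)(x,y)\,dt\Big|\lesssim\la^{\frac{n-1}2}\Big(1+\sum_{(w,t)\in\cA(x,y)}|\det Y_w(t)|^{-1/2}\Big).
\]
\end{lemma}

\begin{proof}
Microlocally on $\frac14<|\xi|<4$, the operator $U(1)$ is a Fourier integral operator quantizing $\vp_1$ \cite[Chs.~10--11]{Zw}. Since the injectivity radius is large, $\vp_1$ has generating function $d(x,y)^2/2$ there. Compose with $\Op(a)$ by stationary phase. Up to a negligible error,
\[
(U(1)\Op(a))(x,y)=h^{-n/2}e^{i(d(x,y)^2+1)/2h}\,c(y,\exp_y^{-1}x),
\]
where $c$ is tame, $|c|\lesssim1$ and $\supp c\subset\supp a$.

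Fix $y$ and lift to the universal cover $\tilde M$, where $\exp_y$ is a diffeomorphism. For $1\le t\le T$ use $v\in T_yM$ as a coordinate, through $\tilde x=\exp_y(tv)$. The Jacobian is
\[
\mathcal J(t,v)=t|v|^{1-n}|\det Y_{v/|v|}(t|v|)|.
\]
By Lemmas \ref{L:stab} and \ref{L:green}, this change of variables and its inverse have all derivatives $\lsa1$ when $(y,v)$ is in a tame neighbourhood of $\supp a$.

Distinct lifts of $x$ are more than $100$ apart. So the lifts within distance $1$ of $\{\exp_y(tv):1\le t\le T,\ (y,v)\in\supp a\}$ correspond to $ch^{K\e}$-separated vectors $tv$ in a ball of radius $2T$. There are therefore $\lsa1$ of them. In particular $\#\cA(x,y)\lsa1$.

The phase $\Phi(t,\tilde x)=d(\tilde x,y)^2/(2t)+t/2$ solves $\partial_t\Phi+(|\nabla\Phi|^2-1)/2=0$. With $\partial_t$ taken at fixed $v$, solve the transport equations
\[
\partial_t(\mathcal J^{1/2}c_j)=\tfrac i2\mathcal J^{1/2}\Delta c_{j-1},\qquad c_{-1}=0,\quad c_0|_{t=1}=c,\quad c_j|_{t=1}=0\ \ (j\ge1).
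\]
Each $c_j$ is supported where $(y,v)\in\supp a$ and has all derivatives $\lsa1$. Also $|c_0|\lesssim\mathcal J^{-1/2}$. In the variables $(t,\tilde x)$,
\[
(\partial_t+iD)\Big(e^{i\Phi/h}\sum_{j\le l}h^jc_j\Big)=-\tfrac i2h^{l+1}e^{i\Phi/h}\Delta c_l .
\]
Sum over lifts to obtain an approximate solution on $M$. The group $U(t)$ preserves Sobolev norms on $M$. So for a fixed large $l$, Duhamel's formula and Sobolev embedding show that $h^{-n/2}$ times this solution equals $(U(t)\Op(a))(\cdot,y)$ up to a uniform error $O_*(h)$, even after $\Op(a)$ is applied.

Applying $\Op(a)$ multiplies each amplitude by $a(x,d\Phi)=a(\vp_t(y,v))$, up to $O_*(h)$. Thus the integral in the lemma is
\[
h^{-n/2}\Big(\sum_{\tilde x\text{ over }x}\int\omega(t)e^{i\Phi(t,\tilde x)/h}a(\vp_t(y,v))\,c_0(t,\tilde x)\,dt+O_*(h)\Big).
\]
For a given $\tilde x$ put $d=d(\tilde x,y)$. On the support, $\partial_t^2\Phi=d^2/t^3\approx1/d$. The only critical point is $t=d$, where $|v|=1$. Stationary phase gives an error $O_*(h^{3/2})$ and a main term that vanishes unless $((y,v),d)\in\cA(x,y)$. The main term is
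\[
\lesssim(hd)^{1/2}\mathcal J(d,v)^{-1/2}=h^{1/2}|\det Y_v(d)|^{-1/2}.
\]
Summing over the $\lsa1$ lifts proves the lemma.
\end{proof}

\section{Curves in dimensions two and three}

Now $\Sigma$ is a curve, and $(n,p)=(2,4)$ or $(3,2)$. Let $T_0\le T\le2L^4$.

\subsection{Reduction to long times}
Fix an even Schwartz function $q\ge0$ with $q\ge1$ on $[-10,10]$ and $\supp\hat q\subset(-1,1)$. Split $q(TD)=(2\pi T)^{-1}\int\hat q(t/T)U(t)\,dt$ using an even cutoff that equals $1$ on $[-5,5]$ and is supported in $(-6,6)$. This gives
\[
q(TD)=q_0(D)+q_+(D)+q_+(D)^*,\qquad q_+(D)=\frac1T\int\omega(t)U(t)\,dt,
\]
with $\omega$ as in Lemma \ref{L:kernel}. For every $l$,
\[
|q_0(s)|\lesssim T^{-1}(1+|s|)^{-l},\qquad|q_+(s)|\lesssim(1+|s|)^{-l}.
\]
Summing over unit windows gives $\|Rq_0(D)R^*\|_{p'\to p}\lesssim N^2/T$. By $TT^*$, for $E=B$ or $E=1-B$,
\begin{equation}\label{TT}
\|ER\one_{|D|\le10/T}\|^2_{2\to p}\lesssim N^2/T+\|ERq_+(D)R^*E^*\|_{p'\to p}.
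\end{equation}
Note that $q_+(D)-\Pi_1q_+(D)\Pi_1$ is negligible.

\subsection{The transverse part on surfaces}

\begin{lemma}\label{L:2d}
If $n=2$ and $\Sigma=\gamma$, then $\|BR\one_{|D|\le1/T_0}\|_{2\to4}^2\lesssim\la^{1/2}/L$.
\end{lemma}

\begin{proof}
We first use a Rellich identity to show that
\begin{equation}\label{rellich}
\|BRu\|_2\lsa\|u\|+\|Du\|.
\end{equation}
Normalize the right side to be $1$, so that $\|u\|_{H_h^2}\lesssim1$. Take $\chi_1\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$. Put $v(y,z)=\chi_1(y)\chi_1(z)B(\chi u(\cdot,z))(y)$. Commuting $h^2\Delta$ with these factors gives $\|v\|_{H_h^1}\lsa1$ and $\|(h^2\Delta+1)v\|\lsa h$.

The metric is $dz^2+g_{11}(y,z)\,dy^2$ with $g_{11}(y,0)=1$. Integration by parts gives
\[
-2\operatorname{Re}\iint_{z>0}(h^2\Delta+1)v\;\partial_z\bar v\,dy\,dz=\int_{z=0}\big(|h\partial_zv|^2+|v|^2-|h\partial_yv|^2\big)dy+O(\|v\|_{H_h^1}^2).
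\]
The left side is $O_*(1)$. Up to a negligible error, $v(\cdot,0)=BRu$. Since $1-\eta^2\ge\theta^2$ on $\supp b$, Plancherel's theorem gives $\theta^2\|BRu\|_2^2\lsa1$. This proves \eqref{rellich}.

Take $T=T_0$ and put $\mathcal K=BRq_+(D)R^*B^*$. By \eqref{rellich}, $\|\mathcal K\|_{2\to2}\lsa1$. Next apply Lemma \ref{L:kernel} with a fixed symbol $a$ equal to $1$ near $S^*M$. The determinants there are $\gtrsim1$, and $B$ has norm $\lsa1$ on $L^1$ and $L^\infty$. So $\|\mathcal K\|_{1\to\infty}\lsa\la^{1/2}$. Interpolation gives $\|\mathcal K\|_{4/3\to4}\lsa\la^{1/4}$. The lemma now follows from \eqref{TT} and \eqref{loc1}.
\end{proof}

\subsection{The tangential part}
For $y\in\Sigma$ let $w_y$ be the unit tangent vector. Suppose that
\begin{equation}\label{H}
\|d\vp_t(w_y)\|\lesssim h^{-\kappa}\qquad\text{for }|t|\le2T,\ y\in\supp\chi .
\end{equation}
The same then holds for $-w_y$, because $\vp_t(-w)=-\vp_{-t}w$. For $T=T_0$, \eqref{H} is automatic.

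Choose a tame $0\le a\le1$ that equals $1$ on the $\theta$-neighbourhood of $Z_{\tan}$ and is supported in its $2\theta$-neighbourhood. Every point of $\supp a$ is within $C\theta$ of some $\pm w_y$. Since $\theta=h^{20\kappa}$, Lemma \ref{L:stab} shows that Lemma \ref{L:kernel} applies. By \eqref{micro}, when $E=1-B$ we may replace $q_+(D)$ in \eqref{TT} by $\Op(a)q_+(D)\Op(a)$. Therefore
\begin{equation}\label{tan}
\|(1-B)R\one_{|D|\le10/T}\|_{2\to p}^2\lesssim\frac{N^2}T+\frac{\la^{\frac{n-1}2}}T\Big(1+\sup_{x,y\in\supp\chi}\mathcal I(x,y)\Big),
\end{equation}
where
\[
\mathcal I(x,y)=\sum_{(w,t)\in\cA(x,y)}|\det Y_w(t)|^{-1/2}.
\]

Write $\cA(x,y)=\cA_+\cup\cA_-$, according as $w$ is within $C\theta$ of $w_y$ or of $-w_y$. \emph{In each class the times are $1$-separated.} Indeed, suppose two elements of one class have times differing by at most $1$. By Lemma \ref{L:stab}, the two geodesics, lifted from the same point, end at lifts of $x$ at distance at most $1+C\theta h^{-\kappa}$. So these lifts coincide. Since $\exp_y$ is injective onto $\tilde M$, the two elements coincide.

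Lemma \ref{L:stab}(3) and Lemma \ref{L:green}, applied at $\pm w_y$, now give
\begin{equation}\label{sq}
\sum_{(w,t)\in\cA(x,y)}\|Y_w(t)^{-1}\|^2\lesssim1,\qquad\#\cA(x,y)\lesssim T.
\end{equation}
We have $|\det Y|^{-1/2}\le\|Y^{-1}\|^{(n-1)/2}$. Since all singular values are $\gtrsim1$, we also have $|\det Y|^{-1/2}\lesssim\|Y^{-1}\|^{1/4}\|Y\|^{-1/4}$. H\"older's inequality, \eqref{sq} and Lemma \ref{L:green} yield the two bounds
\begin{align}
\mathcal I(x,y)&\lesssim T^{1-\frac{n-1}4}\le T^{3/4},\label{I1}\\
\mathcal I(x,y)&\lesssim\Big(\sum_{(w,t)\in\cA(x,y)}\|d\vp_t(w)\|^{-2/7}\Big)^{7/8}.\label{I2}
\end{align}
If the flow is Anosov, then $\|d\vp_t\|\gtrsim e^{ct}$, and \eqref{I2} gives $\mathcal I\lesssim1$. In general we choose $T$ as follows.

\begin{lemma}\label{L:stop}
If $\Sigma=\gamma$ is a geodesic, there is $T=T(\gamma,\la)\in[T_0,2L^4]$ for which \eqref{H} holds and $\sup\mathcal I\lesssim T/L$.
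\end{lemma}

\begin{proof}
Let $w_0$ be the tangent vector at $\gamma(0)$, so that $w_{\gamma(s)}=\vp_sw_0$. Put $\Lambda(t)=\|d\vp_t(w_0)\|$ and $G(t)=\max_{|s|\le t}\Lambda(s)$. Reversing the orientation of $\gamma$ does not change $G$. By the choice of $T_0$, $\log G(4T_0)\le\kappa L/2$.

\emph{Choice of $T$.} For $k\geq0$ put
\[
T_k=2^kT_0,\qquad\ell_k=\tfrac12(1-2^{-1/7})\,2^{-k/7}\kappa L,
\]
so that $\sum_k\ell_k=\kappa L/2$. Let $k$ be the first index for which
\[
T_k\ge L^4\qquad\text{or}\qquad G(4T_{k+1})>e^{\ell_k}G(4T_k).
\]
Set $T=T_k\le2L^4$. By minimality of $k$,
\[
e^{\ell_k}G(4T)\le e^{\ell_0+\dots+\ell_k}G(4T_0)\le h^{-\kappa}.
\]
So \eqref{H} holds. If $T\ge L^4$, then \eqref{I1} gives $\mathcal I\lesssim T^{3/4}\le T/L$, and we are done. Otherwise choose $T'\in(4T,8T]$ with
\[
G(T')=e^{\ell_k}G(4T)\le h^{-\kappa}.
\]
Lemma \ref{L:stab} applies for $|t|\le T'$ on the ball of radius $h^{5\kappa}$ about $w_0$.

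\emph{Growth at almost periods.} Call $t\in[1,4T]$ an almost period if $d(\vp_tw_0,w_0)\le h^{15\kappa}$. We claim that every almost period satisfies
\begin{equation}\label{growth}
\Lambda(t)\ge\tfrac14\exp\big(\ell_kt/(8T)\big).
\end{equation}
Applying $\vp_{-t}$ gives $d(w_0,\vp_{-t}w_0)\le2h^{14\kappa}$. So both points $\vp_{\pm t}w_0$ lie in the ball above. Hence
\[
\Lambda(-t)\le2\|d\vp_{-t}(\vp_tw_0)\|=2\Lambda(t).
\]
For $|s|\le T'$ the chain rule then gives
\[
\Lambda(s\pm t)\le\|d\vp_s(\vp_{\pm t}w_0)\|\,\Lambda(\pm t)\le4\Lambda(s)\Lambda(t).
\]
Every point of $[-T',T']$ is reached from $[-4T,4T]$ by at most $\lceil4T/t\rceil\le8T/t$ steps of size $\pm t$, without leaving $[-T',T']$. Thus $G(T')\le(4\Lambda(t))^{8T/t}G(4T)$. This is \eqref{growth}.

\emph{Returns are almost periods.} Let $y=\gamma(s)$, $x=\gamma(s')$ and $(w,t)\in\cA_+$. The class $\cA_-$ is treated by reversing $\gamma$. Since $\vp_tw\in\supp a$, Lemma \ref{L:stab} shows that $\vp_{t+s}w_0$ is within $Ch^{19\kappa}$ of one of the vectors $\pm\vp_{s'}w_0$.

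The minus sign is impossible. It would put $-\vp_{2t'}w_0$ within $Ch^{19\kappa}$ of $w_0$, where $2t'=t+s+s'$. Applying $\vp_{t'}$ would then put $-\vp_{t'}w_0$ within $Ch^{18\kappa}$ of the opposite unit vector $\vp_{t'}w_0$.

So $t+s-s'$ is an almost period. By Lemma \ref{L:stab} and \eqref{growth},
\[
\|d\vp_t(w)\|\gtrsim\Lambda(t+s-s')\gtrsim\exp\big(\ell_kt/(8T)\big).
\]
The times in each class are $1$-separated, and $T/\ell_k\approx2^{8k/7}$. Thus \eqref{I2} gives
\[
\mathcal I(x,y)\lesssim(1+T/\ell_k)^{7/8}\lesssim2^k\lesssim T/L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{loc1}, $N^2\lesssim\la^{(n-1)/2}$. Take $\chi=1$ on $[-\frac12,\frac12]$, and write $R=BR+(1-B)R$. The window $[\la,\la+L^{-1}]$ lies in $\{|D|\le1/T_0\}$. On it, $BR$ satisfies the required bound by Proposition \ref{P:tr} if $n=3$, and by Lemma \ref{L:2d} if $n=2$.

Take $T$ from Lemma \ref{L:stop}. The window $[\la,\la+L^{-4}]$ lies in $\{|D|\le10/T\}$, and the right side of \eqref{tan} is $\lesssim\la^{(n-1)/2}/L$. This proves \eqref{main}. In the Anosov case use \eqref{tan} with $T=T_0$ and $\mathcal I\lesssim1$. This covers the window $[\la,\la+L^{-1}]$.
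\end{proof}

If $n=3$ and the curvature is nonpositive, then $|\det Y_w(t)|\ge t^2$, so $\mathcal I\lesssim\log T$. Taking $T=T_0$ gives the further bound $\sup_\gamma\cE_2(\gamma;\la,L^{-1})^2\lesssim\la L^{-1}\log L$.

\begin{proof}[Proof of Theorem \ref{T3}]
Use Proposition \ref{P:tr} together with \eqref{tan} for $T=T_0$. In general $\mathcal I\lesssim T_0^{1/2}$ by \eqref{I1}. In the Anosov case $\mathcal I\lesssim1$.

Now suppose that $\Sigma$ has nonvanishing geodesic curvature, and fix $y$. If $\mathcal I(x,y)\ne0$, then one of $\pm w_x$ is within $Ch^{19\kappa}$ of $\{\vp_tw_y:|t|\le T_0\}$. Cover this orbit by $O(T_0)$ unit segments. Let $z(s)$ be the normal part of $\Sigma(s)$ in Fermi coordinates about one of them. At the points in question, $|z|+|z'|\lesssim h^{19\kappa}$. The curvature hypothesis then gives $|z''|\gtrsim1$ there. Since $z'''$ is bounded, these points form a set of measure $O(h^{19\kappa})$.

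So $\mathcal I(\cdot,y)$ vanishes off a set of measure $O(T_0h^{19\kappa})$. By time reversal, so does $\mathcal I(x,\cdot)$. By Schur's test, the operator with kernel $\mathcal I$ has $L^2$ norm $O(T_0^{3/2}h^{19\kappa})=o(1)$. Lemma \ref{L:kernel} is a pointwise bound, so this norm may replace $\sup\mathcal I$ in \eqref{tan}.
\end{proof}

\section{Sharpness}\label{S:sharp}

Fix $x\in\Sigma$ and an orthonormal eigenbasis $e_j$ with frequencies $\la_j$. By the local Weyl law and the pigeonhole principle, there are arbitrarily large $\la$ with
\[
\sum_{\la_j\in[\la,\la+1/L]}|e_j(x)|^2\gtrsim\la^{n-1}/L .
\]
Let $u$ be the $L^2$ normalization of $\sum\overline{e_j(x)}e_j$, summed over this window. Then $|u(x)|\gtrsim\la^{(n-1)/2}L^{-1/2}$. By \cite{Be,Bo}, $\|u\|_\infty\lesssim\la^{(n-1)/2}L^{-1/2}$. Bernstein's inequality $\|\nabla u\|_\infty\lesssim\la\|u\|_\infty$ then gives $|u|\gtrsim|u(x)|$ on a ball of radius $c/\la$ about $x$. Hence, along this sequence,
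\[
\cE_p(\Sigma;\la,L^{-1})\gtrsim\la^{\frac{n-1}2-\frac{n-m}p}L^{-1/2}.
\]
This matches Theorem \ref{T2} and the Anosov case of Theorem \ref{T1}.

On $\R^2/2\pi\mathbb Z^2$, let $\la$ be an integer and let $u$ be the $L^2$ normalization of $\sum_{j^2\le\la/L}e^{i(\la x_1+jx_2)}$. Its spectrum lies in $[\la,\la+L^{-1}]$, and $|u|\approx(\la/L)^{1/4}$ on $\{x_2=0\}$. So Blair's exponent $1/4$ cannot be improved for windows of width $L^{-1}$ in nonpositive curvature. The gain in Theorem \ref{T1} for $n=2$ requires a narrower window.

\end{document}
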